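\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HS}{{\rm HS}}
\newcommand{\loc}{{\rm loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectral dimension and Anderson localization for Schr\"odinger operators with white noise on unbounded fractal spaces}
\author{Claude}
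\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Schr\"odinger operator with a Gaussian white noise potential has pure point spectrum and exponentially decaying eigenfunctions on a class of unbounded fractal spaces of spectral dimension less than two. This holds at all energies and for arbitrarily weak noise. The class contains the infinite Sierpinski gaskets and all planar infinite Sierpinski carpets, so finite ramification is not needed. The main step is a form of Ohm's law: up to a subpolynomial factor, the mean quantum conductance is bounded by the classical Dirichlet energy.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the spectral type of $-\Delta+V$ on unbounded fractal spaces when $V$ is white noise. We give sufficient conditions for localization at all energies on spaces built from copies of one self-similar cell, and we check them for fractafolds based on the Sierpinski gasket ($SG$) and for infinite Sierpinski carpets.

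The model for our result is the theory of the operator $-\psi''+V\psi$ on the line, where three kinds of potentials are classical.
\begin{enumerate}[label=\Roman*.]
\item If $V\to+\infty$, the spectrum is discrete. Under regularity conditions the eigenvalues are counted by Bohr's formula.
\item If $V$ vanishes quickly at infinity, the negative eigenvalues are counted by the estimates of Bargmann and Calogero.
\item If $V$ is stationary and sufficiently random, the spectrum is pure point at all energies, however weak the disorder. This goes back to Goldsheid, Molchanov and Pastur \cite{GMP}. For white noise see \cite{Mi,DL}.
\end{enumerate}
Chen, Molchanov and Teplyaev \cite{CMT} carried item I over to unbounded fractals with a cellular decomposition. They attribute the analogy between nested fractals and the line to finite ramification. Our subject is item III, in their cellular setting. The one-dimensional proofs rest on transfer matrices or on the Riccati equation, and neither is available on a carpet, which no finite set disconnects.

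The scaling theory of localization \cite{AALR,RT} predicts that ramification is irrelevant: all states should be localized as soon as the spectral dimension $d_s$ is less than two, because resistance then grows as a power of the distance. The rigorous results on fractals that we know of concern the bottom of the spectrum. Lifshitz tails were obtained in \cite{PP,BKOP,SWZ1}. Shou, Wang and Zhang \cite{SWZ2} proved localization near the spectral edge on graphs with regular volume growth. Localization at all energies is known on certain trees \cite{Br} and antitrees \cite{Sa}, where the analysis is essentially one-dimensional. Recently, pure point spectrum at every disorder was established for the discrete Anderson model on $\mathbb Z^2$ with uniformly distributed potential \cite{OA}. We do not use that work. We are not aware of an earlier proof of localization at all energies for a Schr\"odinger operator on a continuum fractal such as the gasket or the carpet.

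Our argument starts from Lloyd's observation \cite{Ll} that averaging over a Cauchy potential produces absorption; see \cite{Sab} for a recent comparison of that model with a field of classical conductances. We show that exchanging absorption for Cauchy noise on a very small cell can hardly increase the conductance. The sign comes from time reversal symmetry, as in coherent backscattering. We then show that white noise contains enough Cauchy noise to remove the absorption altogether. The passage from conductance to the spectrum uses spectral averaging \cite{SW,CH} and ideas from \cite{FS,Gr}, all of which are worked out below in the form we need.

\section{Main results}

\subsection{Spectrum of $-\Delta+V$}

\begin{assumption}[The cell]\label{a:cell}
$K$ is a compact metric space with a Borel probability measure $\mu$, and $(\cE_K,\cF_K)$ is a strongly local regular Dirichlet form on $L^2(K,\mu)$ with $\cF_K\subset C(K)$. There are continuous injections $F_1,\dots,F_m$ of $K$, whose images cover $K$ and overlap in null sets, with $\mu=\frac1m\sum_i\mu\circ F_i^{-1}$. There is $r\in(0,1)$ such that every $u\in\cF_K$ satisfies $u\circ F_i\in\cF_K$ and
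\[
\cE_K(u)=\frac1r\sum_{i=1}^m\cE_K(u\circ F_i),\qquad (\operatorname{osc}_K u)^2\le C\,\cE_K(u).
\]
\end{assumption}

The spectral dimension of the cell is $d_s=2\log m/\log(m/r)$, so $r<1$ means $d_s<2$.

Let $K_\infty=\bigcup_\alpha K_\alpha$ be a locally finite union of copies of $K$ which meet only in the copies of a closed null set $\partial K$. We keep the letter $\mu$ for the glued measure and omit it from integrals. Let $\cF_\loc$ consist of the continuous functions whose restriction to each cell belongs to $\cF_K$. Put $\cE=\sum_\alpha\cE_\alpha$, where $\cE_\alpha$ is the copy of $\cE_K$ on $K_\alpha$. Forms are extended to complex functions \emph{bilinearly}, and $\cE(u)=\cE(u,\bar u)$. For a set $S$ of cells, $\cF_S$ consists of the functions in $\cF_\loc$ which vanish on all other cells.

Two cells are adjacent if they intersect. We write $d$ for the resulting graph distance and $B(\alpha,L)$ for its closed balls, and we fix a cell $o$.

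\begin{assumption}[The space]\label{a:space}
The cell graph is connected. There are $C,D>0$, $\zeta\in(0,1]$ and an integer $a\ge2$ such that, for all $\alpha$ and all integers $L\ge1$:
\begin{enumerate}[label=(\alph*)]
\item $|B(\alpha,L)|\le CL^D$;
\item some $\varphi_{\alpha,L}\in\cF_{B(\alpha,aL)}$ with values in $[0,1]$ equals $1$ on the cells of $B(\alpha,L)$ and satisfies $\cE(\varphi_{\alpha,L})\le CL^{-\zeta}$.
\end{enumerate}
\end{assumption}

The potential is $V=U+\sigma\xi$. Here $U$ is a bounded real deterministic function, $\sigma>0$ is arbitrary, and $\xi$ is Gaussian white noise on $(K_\infty,\mu)$. Let $\cP_n$ be the family of subcells $F_{i_1}\circ\dots\circ F_{i_n}(K)$ of all the cells. Let $\xi_n$ be the function equal to $\sigma\xi(w)/\mu(w)$ on each $w\in\cP_n$. For $u,v\in\cF_\loc$, one of them compactly supported, put
\[
\fh(u,v)=\cE(u,v)+\int Uuv+\lim_{n\to\infty}\int\xi_nuv .
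\]
Almost surely the limit exists for all such $u,v$ (Lemma \ref{l:noise}). We say that $u\in\cF_\loc$ \emph{solves $(H-z)u=f$ in $S$} if $\fh(u,v)-z\int uv=\int fv$ for all compactly supported $v\in\cF_S$. The operator $H$ is defined on all $u\in L^2\cap\cF_\loc$ which solve $Hu=f$ everywhere for some $f\in L^2$.

\begin{proposition}\label{p:sa}
Under Assumptions \ref{a:cell} and \ref{a:space}, almost surely $H$ is self-adjoint and $1_{K_\alpha}(H-i)^{-1}$ is compact for every $\alpha$.
\end{proposition}

\begin{theorem}[Localization at all energies]\label{t:main}
Under Assumptions \ref{a:cell} and \ref{a:space}, the following hold for every $\sigma>0$ and every compact interval $I$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, the whole spectrum of $H$ is pure point.
\item There is a nonrandom $c_I>0$ such that, almost surely, every eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\sup_{K_\beta}|\psi|\le C_\psi e^{-c_Id(o,\beta)}$ for all $\beta$.
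\item For every $N$ there is $C_N$ such that, for all $\alpha$, $f\in L^2(K_\alpha)$, $E\in I$, $\eta\in(0,1]$ and $L\ge1$,
\[
\eta\,\EE\sum_{d(\alpha,\beta)\ge L}\|(H-E-i\eta)^{-1}f\|^2_{L^2(K_\beta)}\le C_NL^{-N}\|f\|^2 .
\]
\end{enumerate}
\end{theorem}

Part (iii) is the resolvent form of the statement that all time-averaged moments of the position stay bounded.

\subsection{Conductance version}

For a finite set $\Lambda$ of cells, the form $\fh$ on $\cF_\Lambda$ is closed and bounded below. It defines the Dirichlet operator $H_\Lambda$, whose resolvent we denote by $G_\Lambda(z)$.

\begin{theorem}[Ohm's law]\label{t:ohm}
Let Assumptions \ref{a:cell} and \ref{a:space} hold. Fix a compact interval $I$, $N\ge1$ and $\epsilon\in(0,1)$. If $L$ is large enough, then
\begin{equation}\label{e:ohm}
\eta^2\,\EE\iint|G_\Lambda(E+i\eta;x,y)|^2\,|\varphi(x)-\varphi(y)|^2\le L^\epsilon\,\cE(\varphi)+L^{-N}
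\end{equation}
whenever $|\Lambda|\le L^N$, $E\in I$, $L^{-N}\le\eta\le1$, and $\varphi\in\cF_\loc$ takes values in $[0,1]$.
\end{theorem}

\begin{remark}
The left side of \eqref{e:ohm} is the Kubo--Greenwood expression for the power dissipated under the voltage $\varphi$, and $\cE(\varphi)$ is its classical counterpart. The proof uses Assumption \ref{a:space}(b) only for $L=1$. The decay of $\cE(\varphi_{\alpha,L})$ is what turns \eqref{e:ohm} into localization.
\end{remark}

\subsection{Application of the main results}

\begin{example}[The infinite Sierpinski carpet]
Let $K$ be the standard Sierpinski carpet, $K_\infty=\bigcup_n3^nK$, and let $\Delta$ be the Laplacian of Barlow and Bass. Then $m=8$, and the assumptions hold with $D=d_f=\log8/\log3$ and $\zeta=d_w-d_f>0$, where $d_w$ is the walk dimension. Hence, for every $\sigma>0$, the space $L^2(K_\infty)$ almost surely has an orthonormal basis of exponentially decaying eigenfunctions of $-\Delta+\sigma\xi$. No information about the spectrum of $\Delta$ itself is needed.
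\end{example}

Section \ref{s:local} collects local estimates and proves Proposition \ref{p:sa}. Theorem \ref{t:ohm} is proved in Section \ref{s:ohm}, and Theorem \ref{t:main} in Section \ref{s:loc}. Section \ref{s:ex} verifies the assumptions in examples and indicates the limits of the method.

\section{Local estimates}\label{s:local}

From now on both assumptions are in force, and $z=E+i\eta$ with $E\in I$ and $0\le\eta\le2$. Constants may depend on the space, $U$, $\sigma$ and $I$, but never on the position. We write $\|u\|_S$ for the $L^2$ norm over the cells of $S$, and $\|u\|_{1,S}^2=\|u\|_S^2+\sum_{\alpha\in S}\cE_\alpha(u)$. Inner products are conjugate linear in the first entry.

\subsection{Forms}

Let $\Pi_n$ average a function over each subcell in $\cP_n$. By Assumption \ref{a:cell}, for $w\in\cP_n$ with $w\subset K_\alpha$,
\begin{equation}\label{e:osc}
\operatorname{osc}_wu\le Cr^{n/2}\cE_\alpha(u)^{1/2},\quad
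\|u-\Pi_nu\|_\alpha^2\le C(r/m)^n\cE_\alpha(u),\quad
\sup_{K_\alpha}|u|\le C\|u\|_{1,\alpha}.
\end{equation}
In particular $\|uv\|_{1,\alpha}\le C\|u\|_{1,\alpha}\|v\|_{1,\alpha}$. Let $\nu_{u,v}$ be the energy measure, of total mass $\cE(u,v)$. The Leibniz rule gives
\[
J_\varphi(u,v):=\fh(u,\varphi v)-\fh(v,\varphi u)=\int v\,d\nu_{u,\varphi}-\int u\,d\nu_{v,\varphi}.
\]
If $S$ is the set of cells on which $\varphi$ is not constant, it follows that
\begin{equation}\label{e:J}
|J_\varphi(u,v)|\le C\cE(\varphi)^{1/2}\|u\|_{1,S}\|v\|_{1,S}.
\end{equation}

Put $\omega_\alpha=\sigma\xi(K_\alpha)$ and
\[
A_\alpha=1+\sup_{n\ge0}\frac{\|\xi_{n+1}-\xi_n\|_{L^\infty(K_\alpha)}}{(n+1)m^{n/2}},\qquad
A_S=\max_{\alpha\in S}A_\alpha,\qquad \bar A_S=\max_{\alpha\in S}(A_\alpha+|\omega_\alpha|).
\]
The variable $A_\alpha$ depends only on the \emph{centered noise} $\sigma\xi-\omega_\alpha$ in $K_\alpha$, which is independent of $\omega_\alpha$.

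\begin{lemma}\label{l:noise}
We have $\PP(A_\alpha>t)\le Ce^{-ct^2}$, and
\[
\Big|\lim_n\int_{K_\alpha}(\xi_n-\omega_\alpha)uv\Big|\le CA_\alpha\big(\|u\|_{1,\alpha}\|v\|_\alpha+\|u\|_\alpha\|v\|_{1,\alpha}\big).
\]
\end{lemma}

\begin{proof}
On $K_\alpha$ the function $m^{-n/2}(\xi_{n+1}-\xi_n)$ takes $m^{n+1}$ values, each a centered Gaussian of variance at most $\sigma^2m$. A union bound gives the tail estimate. Since $\Pi_n(\xi_{n+1}-\xi_n)=0$, we may replace $uv$ by $uv-\Pi_nu\,\Pi_nv$ in $\int_{K_\alpha}(\xi_{n+1}-\xi_n)uv$. By \eqref{e:osc} this integral is at most $(n+1)r^{n/2}$ times the claimed bound. Sum over $n$.
\end{proof}

The next lemma is a version of the cutoff Sobolev inequality of Barlow and Bass.

\begin{lemma}\label{l:cacc}
Let $B=B(\alpha,a)$. There is a nonrandom $\phi_\alpha\in\cF_B$ with values in $[0,1]$, equal to $1$ on $K_\alpha$, such that $\cE(\phi_\alpha)\le C$ and
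\[
\|u\|_{1,\alpha}^2\le C\big(\Re\fh(u,\phi_\alpha^2\bar u)\big)_++C\bar A_B^2\|u\|_B^2\qquad(u\in\cF_\loc).
\]
In particular, $\|u\|_{1,\alpha}\le C\bar A_B\|u\|_B$ if $(H-z)u=0$ in $B$, or if $u\in\cF_\Lambda$ and $(H-z)u=0$ in $B\cap\Lambda$.
\end{lemma}

\begin{proof}
Let $\chi=\varphi_{\alpha,1}$ and $\phi=\chi^j$, where $j\ge p+1$ is an integer and $p=\log m/\log(1/r)$. Fix a small $\delta>0$ and a point $x$ with $t=\chi(x)>0$. Take the least $n$ with $r^{n/2}\le\delta t$, and $w\in\cP_n$ containing $x$. By \eqref{e:osc}, $\chi\le2t$ on $w$ and
\[
|\phi u(x)|\le C\delta t\,\cE(\phi u)^{1/2}+C(\delta t)^{-p}(2t)^j\|u\|_B .
\]
Dividing by $t$ bounds $\sup|\chi^{j-1}u|$. For small $\delta$ we obtain
\[
\int|u|^2d\nu_{\phi,\phi}=j^2\int|\chi^{j-1}u|^2d\nu_{\chi,\chi}\le\tfrac14\cE(\phi u)+C\|u\|_B^2 .
\]
Now $\Re\cE(u,\phi^2\bar u)=\cE(\phi u)-\int|u|^2d\nu_{\phi,\phi}$. By Lemma \ref{l:noise}, the potential term in $\fh(u,\phi^2\bar u)$ is at most $\frac14\cE(\phi u)+C\bar A_B^2\|u\|_B^2$ in modulus. Since $\cE_\alpha(u)\le\cE(\phi u)$, the lemma follows.
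\end{proof}

\subsection{Resolvents}

\begin{lemma}\label{l:res}
Let $\Lambda$ be finite, $G=G_\Lambda(z)$ and $\bar A=\bar A_\Lambda$. For $f\in L^2$ and a bounded function $g$,
\begin{equation}\label{e:G}
\|Gf\|_{1,\Lambda}\le C\bar A(1+\|G\|)\|f\|,\qquad \|gG\|_\HS\le C\bar A(1+\|G\|)\|g\|_\Lambda .
\end{equation}
For real $\varphi\in\cF_\loc$ and $\eta>0$,
\begin{equation}\label{e:crude}
\|[G,\varphi]\|_\HS\le C\bar A^2\eta^{-2}\cE(\varphi)^{1/2}.
\end{equation}
Moreover, Wegner's estimate holds in the form
\begin{equation}\label{e:weg}
\PP(\|G\|\ge1/\delta)\le C|\Lambda|^2\delta\qquad(0<\delta\le1).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{l:noise} gives $\cE(u)\le2\fh(u,\bar u)+C\bar A^2\|u\|^2$ on $\cF_\Lambda$, which yields the first bound in \eqref{e:G}. With \eqref{e:osc} it bounds $G$ from $L^2$ to $L^\infty$, which yields the second.

Next, $\int f'[G,\varphi]f=J_\varphi(Gf,Gf')$. Let $(e_i)$ be a real orthonormal basis for $\|\cdot\|_{1,\Lambda}$ on $\cF_\Lambda$. Then $\sum_ie_i(x)^2\le C$ by \eqref{e:osc}, and so
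\[
\sum_{i,j}\Big|\int e_i\,d\nu_{e_j,\varphi}\Big|^2\le\sum_i\int e_i^2\,d\nu_{\varphi,\varphi}\le C\cE(\varphi).
\]
This proves \eqref{e:crude}.

Finally, write $H_\Lambda=H^\circ+\bar\omega$, where $\bar\omega$ is the average of the $\omega_\alpha$ over $\Lambda$. It is Gaussian with variance $\sigma^2/|\Lambda|$ and is independent of $H^\circ$. Summing over the eigenvalues $\lambda_j$ of $H^\circ$, we bound the probability in \eqref{e:weg} by
\[
C\delta|\Lambda|^{1/2}\,\EE\sum_j\frac1{1+(\lambda_j-E)^2}\le C\delta|\Lambda|^{3/2}\,\EE\bar A^2\le C\delta|\Lambda|^2,
\]
where \eqref{e:G} was applied to $H^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sa}]
Almost surely $\bar A_{B(o,L)}\le\log L$ for large $L$. Let $u,v$ be in the domain of $H$ and $\varphi=\varphi_{o,L}$. By \eqref{e:J} and Lemma \ref{l:cacc},
\[
\int\varphi\,(vHu-uHv)=J_\varphi(u,v)=O(L^{-\zeta/2}\log^2L).
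\]
Thus $H$ is symmetric. For $f\in L^2$, the functions $G_{B(o,L)}(\pm i)f$ are bounded in $L^2$ and, by Lemma \ref{l:cacc}, in each norm $\|\cdot\|_{1,\alpha}$. A weak limit solves $(H\mp i)u=f$. So $H\mp i$ are onto and $H$ is self-adjoint. Lemma \ref{l:cacc} and \eqref{e:osc} show that $1_{K_\alpha}(H-i)^{-1}$ maps $L^2$ boundedly to $L^\infty(K_\alpha)$, so it is Hilbert--Schmidt.
\end{proof}

We recall spectral averaging. Let $\Phi$ be analytic in the upper or the lower half-plane, with $\Im\Phi$ of constant sign and $|\Phi(s)|\le b/|\Im s|$. By the Herglotz representation, its boundary values satisfy $\int_{\mathbb R}|\Im\Phi|\le\pi b$. Now let $H'$ be $H$ or $H_\Lambda$, possibly minus $i$ times a bounded nonnegative function. For $\eta>0$ and $f\in L^2(K_\beta)$, the preceding fact applies to $\langle f,(H'-z)^{-1}f\rangle$ as a function of $\omega_\beta$ in the lower half-plane. Hence
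\begin{equation}\label{e:sa}
\int_{\mathbb R}\Im\langle f,(H'-z)^{-1}f\rangle\,d\omega_\beta\le\pi\|f\|^2 .
\end{equation}

\subsection{A strong absorber on a small cell}

For $w\in\cP_n$ put $p_w=m^n1_w$, a probability density, and let $\|\cdot\|_p$ be the norm of $L^2(p_w\mu)$. The next lemma says that a strong absorber on $w$ makes solutions small there, on average and whatever happens away from $w$.

\begin{lemma}\label{l:abs}
Let $\alpha\in\Lambda$, $w\subset K_\alpha$, $B=B(\alpha,3a)\cap\Lambda$, $\eta>0$ and $M,b\ge1$. Let $f\in L^2$ be nonrandom and vanish on the cells of $B$. Put
\[
u=G_\Lambda(z)f,\qquad u^w=(H_\Lambda-iMp_w-z)^{-1}f .
\]
If $\EE_B$ averages over the noise in $B$ only, then
\[
\EE_B\|u^w\|_p^2\le C\,\EE_B\Big[\big(b^4M^{-1/2}+e^{-cb^2}A_B^6\big)\|u\|_B^2\Big].
\]
\end{lemma}

\begin{proof}
Let $H^\bullet$ and $\fh^\bullet$ be obtained from $H_\Lambda$ and $\fh$ by replacing $\omega_\beta$ with $-i$ for every $\beta\in B$. Let $u^\bullet$ and $v$ be the corresponding versions of $u$ and $u^w$. They do not depend on $\omega=(\omega_\beta)_{\beta\in B}$. Lemma \ref{l:cacc} holds for $\fh^\bullet$ inside $B$ with $A$ in place of $\bar A$. Put $B'=B(\alpha,2a)\cap\Lambda$ and $A=A_{B'}$.

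\emph{Step 1.} With $G^w=(H_\Lambda-iMp_w-z)^{-1}$ we have
\[
u^w=v-\sum_{\beta\in B}(\omega_\beta+i)\,G^w1_{K_\beta}v .
\]
Also $M\|G^wg\|_p^2\le\Im\langle g,G^wg\rangle$ for every $g$. Therefore \eqref{e:sa} gives
\begin{equation}\label{e:s1}
\EE_\omega\|u^w\|_p^2\le2\|v\|_p^2+CM^{-1}\|v\|_B^2 .
\end{equation}

\emph{Step 2.} The difference $y=v-u^\bullet$ solves $(H^\bullet-z)y=iMp_wv$. Pairing with $y$ and taking imaginary parts,
\begin{equation}\label{e:s2}
M\|v\|_p^2+\|y\|_B^2\le M|\langle u^\bullet,v\rangle_p| .
\end{equation}
So $\|v\|_p\le\|u^\bullet\|_p$ and $\|y\|_B^2\le M\|u^\bullet\|_p^2$. Lemma \ref{l:cacc} and \eqref{e:osc} now give
\[
\|u^\bullet\|_p+\|u^\bullet\|_{1,B(\alpha,a)}\le CA\|u^\bullet\|_B,\qquad
\|y\|_{1,B(\alpha,a)}\le CA^2M^{1/2}\|u^\bullet\|_B .
\]
Testing the equation for $y$ with $\phi_\alpha\overline{u^\bullet}$, we find $M|\langle u^\bullet,v\rangle_p|\le CA^4M^{1/2}\|u^\bullet\|_B^2$. Together with \eqref{e:s1} and \eqref{e:s2} this yields
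\begin{equation}\label{e:s3}
\EE_\omega\|u^w\|_p^2\le CA^4M^{-1/2}\|u^\bullet\|_B^2 .
\end{equation}

\emph{Step 3.} We treat the event $A>b$ by resampling. Replace the centered noise in $B'$ by an independent copy, and mark the new objects with a tilde. Put $A'=A\tilde A_B$, which dominates both $A_B$ and $\tilde A_B$. The difference $y=u^\bullet-\tilde u^\bullet$ satisfies, for $g\in\cF_\Lambda$,
\[
\Big|\fh^\bullet(y,g)-z\int yg\Big|\le\Theta\|g\|_{1,B'},\qquad \Theta=CA'^2\|\tilde u^\bullet\|_B,
\]
by Lemmas \ref{l:noise} and \ref{l:cacc}. Taking $g=\bar y$ and imaginary parts gives $\|y\|_B^2\le\Theta\|y\|_{1,B'}$. Lemma \ref{l:cacc} then gives $\|y\|_{1,B'}^2\le CA'^2\Theta\|y\|_{1,B'}$. Hence $\|y\|_B\le CA'\Theta$, and $\|u^\bullet\|_B\le CA'^3\|\tilde u^\bullet\|_B$. By independence,
\[
\EE_B\big[A^41_{A>b}\|u^\bullet\|_B^2\big]\le C\,\EE\big[A^{10}1_{A>b}\big]\,\EE_B\big[A_B^6\|u^\bullet\|_B^2\big]\le Ce^{-cb^2}\EE_B\big[A_B^6\|u^\bullet\|_B^2\big].
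\]

\emph{Step 4.} Since $\|1_B(H^\bullet-z)^{-1}1_B\|\le1$, the resolvent identity gives $\|u^\bullet\|_B\le3\|u\|_B$ when all $|\omega_\beta|\le1$. Thus $\|u^\bullet\|_B^2\le C\EE_\omega\|u\|_B^2$. Combine this with \eqref{e:s3} and Step 3.
\end{proof}

\section{Ohm's law}\label{s:ohm}

Fix $\Lambda$, $E$ and $\varphi$ as in Theorem \ref{t:ohm}. Let $h$ be the function equal on each cell $K_\alpha$ to the mean $h_\alpha$ of $\varphi$ there. We write
\[
G=G_\Lambda(E+i\eta),\qquad X=[G,h],\qquad Q_\eta=\eta^2\|X\|_\HS^2,\qquad\bar A=\bar A_\Lambda .
\]
By \eqref{e:osc} and \eqref{e:G},
\begin{equation}\label{e:h}
\sum_{d(\alpha,\beta)\le3a}|h_\alpha-h_\beta|^2\le C\cE(\varphi),\qquad
\eta\|[G,h-\varphi]\|_\HS\le C\bar A\,\cE(\varphi)^{1/2}.
\end{equation}
It therefore suffices to bound $\EE Q_\eta$.

\subsection{Exchanging absorption for noise}

Fix $n$ and $M\ge1$. Below, $w$ runs over the subcells in $\cP_n$ which lie in $\Lambda$. The variables $v_w=\sigma\xi(w)$ are independent Gaussians of variance $\sigma^2m^{-n}$, and they are independent of the fine noise $\sigma\xi-\xi_n$. Increasing $v_w$ by $s$ adds $sp_w$ to the potential.

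Let $\vartheta$ be smooth and even, with $1_{[-1,1]}\le\vartheta\le1_{[-2,2]}$. Define
\[
k(s)=\frac{1-\vartheta(M/s)}{\pi s^2},\qquad
\cL F=\sum_wm^{-n}\ {\rm p.v.}\!\int k(s)\big[F(v_w+s)-F(v_w)\big]\,ds .
\]
So $\cL$ generates independent Cauchy processes whose jumps are cut off at size $M$. We also need the operators
\[
g_w=m^n1_wG1_w,\qquad Z_w=(1-iMg_w)^{-1},\qquad\Psi_w=X1_w,
\]
all defined on $L^2(w)$. Since $\Im g_w\ge0$, we have $\|Z_w\|\le1$. Put
\[
R_\eta=\eta^2\sum_w\big(\|\Psi_w(1-\Pi_n)\|_\HS^2+\|\Psi_wZ_w\|_\HS^2\big).
\]

\begin{proposition}\label{p:key}
For every realization of the noise, and with $C$ independent of $n$ and $M$,
\[
\cL Q_\eta\le\partial_\eta Q_\eta+C\eta^{-1}(Q_\eta R_\eta)^{1/2}.
\]
\end{proposition}

\begin{proof}
In this proof, norms and inner products of operators are Hilbert--Schmidt. The transpose is taken in the bilinear pairing. As $H_\Lambda$ is real, $G^T=G$, $G^*=\bar G$ and $X^T=-X$.

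Fix $w\subset K_\alpha$, drop it from the notation, and put $W=G1_w$. Then $\Psi=(h_\alpha-h)W$. Adding $sp_w$ to the potential changes $G$ by $-m^nWT_sW^T$, where $T_s=s(1+sg)^{-1}=(g+1/s)^{-1}$. It therefore changes $X$ by $m^n(Y_s^T-Y_s)$, where $Y_s=\Psi T_sW^T$. The contribution of $w$ to $\cL\|X\|^2$ is thus
\begin{equation}\label{e:exp}
-4\Re\langle X,\Psi\,\Phi(g)W^T\rangle+2m^n\int k(s)\big(\|Y_s\|^2-\Re\langle Y_s,Y_s^T\rangle\big)ds,
\end{equation}
with $\Phi(g)={\rm p.v.}\int k(s)T_s\,ds$. We compare it with the identity
\begin{equation}\label{e:der}
\eta^{-2}\partial_\eta Q_\eta=\sum_w\Big(4\Re\langle X,i\Psi_wW_w^T\rangle+\frac2\eta\|\Psi_w\|^2\Big),
\end{equation}
which follows from $\partial_\eta G=i\sum_wW_wW_w^T$.

\emph{The linear term.} For $\Im\lambda>0$, the substitution $u=1/s$ gives $\Phi(\lambda)=-i+\Phi_1(\lambda)$, where
\[
\Phi_1(\lambda)=-\frac1\pi\int\frac{\vartheta(u)\,du}{M\lambda+u}.
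\]
The function $(1-iM\lambda)\Phi_1(\lambda)$ is bounded in the upper half-plane, uniformly in $M$. Apply von Neumann's inequality to $g+i\delta$ and let $\delta\downarrow0$. This gives $\|\Psi\Phi_1(g)\|\le C\|\Psi Z\|$.

Commuting the identity $G-\bar G=2i\eta G\bar G$ with $h$ gives
\[
2i\eta X\bar G=X-(1+2i\eta G)\bar X .
\]
The operator $1+2i\eta G$ is unitary, so $\|X\bar W\|\le\|\Psi\|/\eta$. The term $-i$ in $\Phi$ reproduces the first term of \eqref{e:der}. What remains of the linear term is at most
\[
4|\langle X\bar W,\Psi\Phi_1(g)\rangle|\le C\eta^{-1}\|\Psi\|\,\|\Psi Z\| .
\]

\emph{The quadratic term.} We have $m^nW^T\bar W=\Im g/\eta$ and $T_s(\Im g)T_s^*=-\Im T_s$. Spectral averaging in $u=1/s$ gives $0\le\int k(s)(-\Im T_s)\,ds\le1$. Hence every Hilbert--Schmidt operator $\Psi'$ on $L^2(w)$ satisfies
\begin{equation}\label{e:quad}
m^n\int k(s)\|\Psi'T_sW^T\|^2ds\le\eta^{-1}\|\Psi'\|^2 .
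\end{equation}
With $\Psi'=\Psi$, this bounds the term $\|Y_s\|^2$ in \eqref{e:exp} by the second term of \eqref{e:der}.

Now split $Y_s=Y_s'+Y_s''$ according to $\Psi=\Psi\Pi_n+\Psi(1-\Pi_n)$. On $L^2(w)$ the projection $\Pi_n$ has rank one. So $Y_s'=e f^T$ for two vectors $e,f$, and
\[
\langle Y_s',Y_s'^T\rangle=|\langle e,f\rangle|^2\ge0 .
\]
This is the sign on which the argument rests. It gives
\[
-\Re\langle Y_s,Y_s^T\rangle\le2\|Y_s'\|\|Y_s''\|+\|Y_s''\|^2 .
\]
By \eqref{e:quad} and Cauchy--Schwarz, this term contributes at most $6\eta^{-1}\|\Psi\|\|\Psi(1-\Pi_n)\|$ to \eqref{e:exp}. Sum over $w$, using $\sum_w\|\Psi_w\|^2=\|X\|^2$.
\end{proof}

\subsection{Removing the Cauchy noise from a Gaussian}

Put $\ell=\log L$. Since $d_s<2$, we can fix $\kappa\in(0,\frac14)$ with $(1-2\kappa)\,2/d_s\ge1+2\kappa$. Choose
\[
\ell^{1-2\kappa}\le m^n<m\,\ell^{1-2\kappa},\qquad M=\ell^{\kappa/4},\qquad b=\ell^{\kappa/40},\qquad t_0=L^{-\epsilon/4}.
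\]
Then $(m/r)^n\ge\ell^{1+2\kappa}$. A quantity is \emph{negligible} if it decays faster than every power of $L$, uniformly in the other parameters.

Let $\rho$ be the density of $v_w$, and let $s_0^2=\sigma^2m^{-n}$ be its variance. We run the Cauchy process backwards from $\rho$ by setting
\[
\rho_t(v)=\frac1{2\pi}\int e^{ivy-s_0^2y^2/2+t\psi(y)}dy,\qquad\psi(y)=m^{-n}\int k(s)(1-\cos sy)\,ds .
\]
Then $\rho_t$ is a real Schwartz function of integral one, $\rho_0=\rho$, and $\partial_t\rho_t=-\cL\rho_t$, where $\cL$ acts on a single variable. It need not be positive, but it nearly is.

\begin{lemma}\label{l:rho}
For large $L$ and $0\le t\le t_0$ there is a probability density $\rho_t^+$ such that $|\rho_t^+/\rho-1|\le m^{-n}$, and such that $\int(1+|v|)^j|\rho_t^+-\rho_t|\,dv$ is negligible for every $j$.
\end{lemma}

\begin{proof}
The function $\psi$ is entire, with $|\psi(y)|\le m^{-n}M|y|^2e^{M|\Im y|}$. Put $\bar v=s_0\ell^{(1+\kappa)/2}$. Then $M\bar v/s_0^2\le C\ell^{1-\kappa/4}=o(\ell)$. On the strip $|\Im y|\le\bar v/s_0^2$ we therefore have
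\[
t|\psi(y)|\le L^{-\epsilon/5}s_0^2|y|^2 .
\]
For $|v|\le\bar v$, move the contour to $\Im y=v/s_0^2$. With $\mathcal N$ a standard normal variable,
\[
\rho_t(v)/\rho(v)=\EE\,e^{t\psi(\mathcal N/s_0+iv/s_0^2)}=1+O(L^{-\epsilon/6}).
\]
For $|v|>\bar v$, move it to $\Im y=\pm\bar v/s_0^2$ instead. This gives $|\rho_t(v)|\le Cs_0^{-1}e^{-\bar v|v|/2s_0^2}$. All moments of this tail are negligible, because $\bar v^2/s_0^2=\ell^{1+\kappa}$. Take $\rho_t^+$ proportional to $\rho_t$ on $[-\bar v,\bar v]$ and to $\rho$ elsewhere, with the same normalizing constant.
\end{proof}

Let $\EE_t$ and $\EE_t^+$ be the integrals obtained by giving every $v_w$ the density $\rho_t$ or $\rho_t^+$, respectively. The law of the fine noise is left unchanged. We record three consequences of Lemma \ref{l:rho}.
\begin{enumerate}[label=(P\arabic*)]
\item Under $\EE_t^+$ the cells are independent. On each cell, the density with respect to the white noise law is bounded above and below by positive constants.
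\item Hence $\EE_t^+\bar A^j\le C_j\ell^j$, and the event $\bar A^2>\ell^{1+\kappa}$ has negligible probability.
\item If $|F|\le(L\bar A)^C$, then $\EE_tF-\EE_t^+F$ is negligible. Indeed, there are only polynomially many $w$, and $\bar A$ is at most $Cm^n\max|v_w|$ plus the value of $\bar A$ for the fine noise.
\end{enumerate}
For $L^{-N}\le\eta\le2$, the bound in (P3) holds for $Q_\eta$, $R_\eta$, $\partial_\eta Q_\eta$ and $\cL Q_\eta$. This follows from \eqref{e:G} and the resolvent identity; for $\cL Q_\eta$, bound the second derivatives in $v_w$.

\subsection{Proof of the conductance bound}

\begin{lemma}\label{l:R}
Uniformly in $0\le t\le t_0$ and $L^{-N}\le\eta\le2$, up to a negligible term,
\[
\EE_t^+R_\eta\le o(1)\,\EE_t^+Q_\eta+C\ell^2\cE(\varphi)\qquad(L\to\infty).
\]
\end{lemma}

\begin{proof}
For $w\subset K_\alpha$ we have
\[
\Psi_w^T=1_wG(h_\alpha-h),\qquad(\Psi_wZ_w)^T=1_w(H_\Lambda-iMp_w-z)^{-1}(h_\alpha-h).
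\]
Let $B=B(\alpha,3a)\cap\Lambda$. Split $h_\alpha-h$ into its part on $B$ and its part $f_\alpha$ off $B$. By \eqref{e:G}, $\eta\|1_{K_\alpha}G\|_\HS\le C\bar A$. With $\|Z_w\|\le1$ and \eqref{e:h}, the parts on $B$ contribute at most $C\bar A^2\cE(\varphi)$ to $R_\eta$.

For the other parts, let $e$ run through an orthonormal basis and put $u=Gf_\alpha e$. By \eqref{e:osc} and Lemma \ref{l:cacc},
\[
\|(1-\Pi_n)u\|_\alpha^2\le C\ell^{-1-2\kappa}\bar A^2\|u\|_B^2 .
\]
Moreover, $\sum_{w\subset K_\alpha}\|1_wu^w\|^2$ is the average over $w$ of $\|u^w\|_p^2$. By (P1), Lemma \ref{l:abs} remains true under $\EE_t^+$. So these parts contribute to $\EE_t^+R_\eta$ at most
\[
C\,\EE_t^+\Big[\big(\ell^{-1-2\kappa}\bar A^2+b^4M^{-1/2}+e^{-cb^2}\bar A^6\big)\,\eta^2\sum_\alpha\|1_BGf_\alpha\|_\HS^2\Big].
\]
The factor in parentheses is $o(1)$ when $\bar A^2\le\ell^{1+\kappa}$, and the complementary event contributes negligibly. Finally, on a cell $\beta\in B$ write $h_\alpha-h=(h_\beta-h)+(h_\alpha-h_\beta)$. This shows that
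\[
\eta^2\sum_\alpha\|1_BGf_\alpha\|_\HS^2\le CQ_\eta+C\bar A^2\cE(\varphi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ohm}]
Put $q(t)=\EE_tQ_{\eta+t}$ and $\epsilon'=\epsilon/4N$. The generator $\cL$ is symmetric for Lebesgue measure, so
\[
q'(t)=\EE_t\big(\partial_\eta Q_{\eta+t}-\cL Q_{\eta+t}\big).
\]
Replace $\EE_t$ by $\EE_t^+$, apply Proposition \ref{p:key}, Cauchy--Schwarz and Lemma \ref{l:R}, and return to $\EE_t$. For large $L$ we obtain
\[
q'(t)\ge-\frac{\epsilon'q(t)+\Xi}{\eta+t},\qquad\Xi=C_{\epsilon'}\ell^2\cE(\varphi)+\text{negligible}.
\]
Thus $(\eta+t)^{\epsilon'}(q(t)+\Xi/\epsilon')$ is nondecreasing on $[0,t_0]$. At $t=t_0$, the estimates \eqref{e:crude} and \eqref{e:h} give $q(t_0)\le C\ell^4t_0^{-2}\cE(\varphi)$, up to a negligible term. Since $(2/\eta)^{\epsilon'}\le2L^{\epsilon/4}$, we conclude that
\[
\EE Q_\eta=q(0)\le C\ell^4L^{3\epsilon/4}\cE(\varphi)+\text{negligible}.
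\]
By \eqref{e:h}, this implies \eqref{e:ohm}.
\end{proof}

\section{From conductance to localization}\label{s:loc}

In this section $0\le\eta\le1$, and all estimates are uniform in $E\in I$, in $\eta$ and in the position. A \emph{solution in $S$} means a solution of $(H-z)u=0$ in $S$. Events which assert the existence of a solution with some property are projections of Borel sets. They are therefore measurable, jointly in the noise and in $z$, after completion.

\subsection{Annuli}

Fix a cell $\alpha$ and integers $L$ and $J$. Put $L_j=(3a)^jL$ and
\[
\varphi_j=\varphi_{\alpha,L_j},\qquad\chi_j=\varphi_{J+j}-\varphi_{J-j}\quad(1\le j<J),\qquad\Lambda=B(\alpha,L_{2J})\setminus B(\alpha,L_0).
\]
Then $0\le\chi_j\le1$, $\chi_j\chi_{j+1}=\chi_j$ and $\cE(\chi_j)\le CL^{-\zeta}$. For large $L$, the function $\chi_j$ vanishes within distance $a$ of every cell on which $\chi_{j+1}$ is not constant. Put $\gamma=\zeta/20$.

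\begin{lemma}\label{l:ann}
For every $N$ there is $J$ such that, for large $L$, with probability at least $1-L^{-\gamma}$, every solution $u$ in $\Lambda$ satisfies $\|\chi_1u\|\le L^{-N}\|u\|_\Lambda$.
\end{lemma}

\begin{proof}
Let $N'=N+2D+3$, $\eta_*=\max(\eta,L^{-N'})$ and $z_*=E+i\eta_*$. Let $i_*=\lceil N'/\gamma\rceil$, and choose $\tau\in[1,L^\gamma]$ with $\tau^{-i_*}=\eta_*$. Put
\[
S_i=\tau^{-i}G_\Lambda(E+\sqrt{-1}\,\tau^{-i})\qquad(0\le i\le i_*),
\]
so that $\|S_i\|\le1$. For any fixed $J$ and large $L$, Theorem \ref{t:ohm} gives $\EE\|[S_i,\chi_j]\|^2\le L^{-10\gamma}$. Together with \eqref{e:weg}, this shows that with probability at least $1-L^{-\gamma}$,
\begin{equation}\label{e:good}
\|[S_i,\chi_j]\|\le L^{-3\gamma}\ \text{ for all }i,j,\qquad\|G_\Lambda(z_*)\|\le L^{2D+1},\qquad\bar A_\Lambda\le\log L .
\end{equation}
We work on this event, and put $b_i(s)=\max_j\|(1-\chi_{j+s})S_i\chi_j\|$.

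\emph{Claim.} For all $i\le i_*$ and $N''$, there is $s$, independent of $J$ and $L$, such that $b_i(s)\le L^{-N''}$ for large $L$.

Let $i=0$ and $v=S_0\chi_jf$. For $j'\ge j$ and $\psi=1-\chi_{j'+1}$, test the equation for $v$ with $\psi^2\bar v$ and take imaginary parts. By \eqref{e:J} and Lemma \ref{l:cacc},
\[
\|\psi v\|^2=\tfrac12|J_{\psi^2}(v,\bar v)|\le CL^{-\zeta/2}\log^2L\;\|(1-\chi_{j'})v\|^2 .
\]
Iteration gives $b_0(s)\le L^{-s\gamma}$.

For the induction step let $\theta=\sqrt{-1}\,(1-1/\tau)$. The resolvent identity reads $(1+\theta S_i)S_{i+1}=S_i/\tau$. Hence
\[
P:=(1+\theta S_i)^{-1}=1-\theta\tau S_{i+1},\qquad\|P\|\le2\tau,\qquad[S_{i+1},\chi]=\tau^{-1}P[S_i,\chi]P .
\]
Let $j'=j+s$ and $j''=j'+t$, with $s,t\ge1$. Then
\[
(1-\chi_{j''+1})S_{i+1}\chi_j=\tau^{-1}(1-\chi_{j''+1})P\,[S_i,\chi_{j''}]\,\big(\chi_{j'}+(1-\chi_{j'})\big)P\chi_j .
\]
Here $[S_i,\chi_{j''}]\chi_{j'}=(1-\chi_{j''})S_i\chi_{j'}$ and $(1-\chi_{j'})P\chi_j=-\theta\tau(1-\chi_{j'})S_{i+1}\chi_j$. By \eqref{e:good},
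\[
b_{i+1}(s+t+1)\le L^{2\gamma}b_i(t)+L^{-\gamma}b_{i+1}(s).
\]
Iterating $k$ times gives $b_{i+1}(1+k(t+1))\le2L^{2\gamma}b_i(t)+L^{-k\gamma}$. This proves the claim.

We can therefore choose $J$ so that $\|(1-\chi_{J-2})G_\Lambda(z_*)\chi_1\|\le L^{-N'}$. Let $u$ be a solution in $\Lambda$, let $\|f\|=1$, and put $v=G_\Lambda(z_*)\chi_1f$ and $\chi=\chi_{J-1}$. Then
\[
\int\chi_1fu=J_\chi(v,u)+(z-z_*)\int\chi uv .
\]
By \eqref{e:J} and Lemma \ref{l:cacc}, the first term is at most $CL^{-N'}\log^2L\,\|u\|_\Lambda$. The second is at most $L^{-N'+2D+1}\|u\|_\Lambda$.
\end{proof}

\subsection{Balls}

Call $B(\alpha,R)$ \emph{regular} if every solution in it satisfies $\|u\|_\alpha\le\frac12\max_{\beta\in B(\alpha,R)}\|u\|_\beta$. This depends only on $z$ and on the noise in the ball.

\begin{lemma}\label{l:ball}
The probability that $B(\alpha,R)$ is not regular decays faster than every power of $R$.
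\end{lemma}

\begin{proof}
Fix $N$. Take $J$ from Lemma \ref{l:ann} for the exponent $N+3D+1$. The ball $B=B(\alpha,R)$ contains $k>N/\gamma$ disjoint annuli of that lemma, all with $L\ge c_{k,J}R$. By independence and \eqref{e:weg}, with probability $1-O(R^{-N})$, at least one of them satisfies the conclusion of the lemma, $\|G_B(z)\|\le R^{N+2D}$, and $\bar A_B\le\log R$.

Let $u$ be a solution in $B$. For $f\in L^2(K_\alpha)$ we have $\int fu=J_{\varphi_J}(G_B(z)f,u)$, where $\varphi_J$ belongs to the good annulus. The function $\chi_1$ equals $1$ within distance $a$ of the cells on which $\varphi_J$ varies. So \eqref{e:J}, \eqref{e:G} and Lemma \ref{l:cacc} give $\|u\|_\alpha\le CR^{-D-1}\log^2R\,\|u\|_B$. For large $R$ this implies regularity.
\end{proof}

\begin{proposition}\label{p:exp}
There is $c>0$ such that, outside an event of negligible probability, every solution in $B(\beta,L)$ satisfies
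\begin{equation}\label{e:expdec}
\|u\|_\beta\le e^{-cL}\|u\|_{B(\beta,L)} .
\end{equation}
\end{proposition}

\begin{proof}
Fix a large $R_0\ge80$, and use only radii of the form $2^jR_0$, $j\ge0$. For a cell $\alpha$, let $R_\alpha$ be the least such radius for which $B(\alpha,R_\alpha)$ is regular. By Lemma \ref{l:ball} we may assume that $R_\alpha\le\sqrt L$ throughout $B(\beta,L)$.

We may also assume that there is no $R\le\sqrt L$ with the following property: there are $k=\lceil L/R^2\rceil$ disjoint irregular balls of radius $R$ whose centers lie on a path of length at most $L$ starting at $\beta$. To see this, count the sequences of centers by first choosing the successive distances, and then using Assumption \ref{a:space}(a). There are at most $(CR^2)^{(D+1)k}$ of them. By independence, the event has probability at most
\[
\big[(CR^2)^{D+1}\,\varpi(R)\big]^k,
\]
where $\varpi(R)$ is the bound from Lemma \ref{l:ball}. The bracket is at most $\frac12$ if $R_0$ is large, which makes the terms with $R\le L^{1/4}$ negligible. For $R>L^{1/4}$ the bracket itself is negligible.

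Let $u$ be a solution. Starting from $\beta_0=\beta$, choose $\beta_{i+1}\in B(\beta_i,R_{\beta_i})$ with $\|u\|_{\beta_{i+1}}\ge2\|u\|_{\beta_i}$. Stop on leaving $B(\beta,L/2)$. If this never happens, then $\|u\|_\beta=0$. Otherwise it suffices to show that the number of steps is at least $L/(10R_0)$.

Thin out the chain of balls $B(\beta_i,R_{\beta_i})$ by passing from each ball to the last one that meets it. In the thinned chain, nonconsecutive balls are disjoint, and the radii add up to at least $L/4$. Keep an initial segment whose radii add up to a number between $L/5$ and $L/4$. Its centers lie on a path of length at most $L$ starting at $\beta$.

A ball of radius $2R>R_0$ in this segment contains a concentric irregular ball of radius $R$. There are fewer than $2L/R^2$ such balls, since otherwise those with even positions, or those with odd positions, would form an excluded configuration. So the radii larger than $R_0$ add up to at most $\sum_R4L/R\le8L/R_0\le L/10$. At least $L/(10R_0)$ balls of radius $R_0$ remain.
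\end{proof}

\subsection{Proof of localization}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\alpha$. Let $\Omega_L(z)$ be the event that, for every $\beta$ with $d(\alpha,\beta)\ge L$, all solutions in the ball of radius $\lfloor d(\alpha,\beta)/2\rfloor$ around $\beta$ satisfy \eqref{e:expdec} with that radius in place of $L$. By Proposition \ref{p:exp} its complement has negligible probability. It does not depend on the noise in $B(\alpha,L/3)$.

(iii) Let $f\in L^2(K_\alpha)$ and $u=(H-z)^{-1}f$. Since $\eta\|u\|^2=\Im\langle f,u\rangle$,
\[
\eta\sum_{d(\alpha,\beta)\ge L}\|u\|_\beta^2\le\big(Ce^{-cL/2}+1_{\Omega_L(z)^c}\big)\Im\langle f,u\rangle .
\]
Average first over $\omega_\alpha$, using \eqref{e:sa}, and then over the remaining noise.

(i) Let $f_c$ be the continuous component of $f$, and let $\varrho_c$ be its spectral measure. Let $B$ be a finite set of cells. By Proposition \ref{p:sa} and the RAGE theorem,
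\[
\eta\int_{\mathbb R}\|1_B(H-E-i\eta)^{-1}f_c\|^2dE\to0\qquad(\eta\downarrow0).
\]
The continuous and pure point components of $(H-E-i\eta)^{-1}f$ are orthogonal. It follows that
\[
\varrho_c(I)\le\liminf_{\eta\downarrow0}\frac\eta\pi\int_I\|(1-1_B)(H-E-i\eta)^{-1}f\|^2dE .
\]
By Fatou's lemma and (iii), $\EE\varrho_c(I)=0$. Countably many such $f$ span a dense subspace, and countably many intervals cover $\mathbb R$.

(ii) Take $\alpha=o$, and let $\mathcal Z$ be the random set of $E\in I$ for which no $\Omega_L(E)$ occurs. By Fubini's theorem, $\mathcal Z$ is almost surely Lebesgue null. As the events $\Omega_L(E)$ increase with $L$, the set $\mathcal Z$ does not depend on any single $\omega_\beta$. For $f\in L^2(K_\beta)$, \eqref{e:sa} shows that the spectral measure of $f$, averaged over $\omega_\beta$, is absolutely continuous. Hence almost surely $\mathcal Z$ has zero spectral measure, and contains no eigenvalue. An eigenfunction $\psi$ with eigenvalue in $I$ therefore satisfies $\|\psi\|_\beta\le e^{-cd(o,\beta)/3}\|\psi\|$ for all distant $\beta$. Lemma \ref{l:cacc} and \eqref{e:osc} turn this into the uniform bound.
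\end{proof}

\section{Examples}\label{s:ex}

\subsection{The line}

For $K=[0,1]$ and $K_\infty=\mathbb R$ the assumptions hold with $m=2$, $r=\frac12$ and $D=\zeta=1$. We recover localization for white noise on the line \cite{Mi,DL}, by a proof which does not use ordinary differential equations.

\subsection{Infinite fractafolds based on the Sierpinski gasket}

\begin{proposition}
Theorem \ref{t:main} holds on every infinite blow-up of the Sierpinski gasket in $\mathbb R^k$, $k\ge2$, and on the ladder periodic fractafold based on $SG$ considered in \cite{CMT}.
\end{proposition}

\begin{proof}
The standard form satisfies Assumption \ref{a:cell} with $m=k+1$ and $r=(k+1)/(k+3)$; see \cite{Ki}. In a blow-up, the simplices made of $m^n$ cells have diameter at most $2^n$, and disjoint ones are at distance at least $c2^n$. Assign the value $1$ to the vertices of the simplices that meet $B(\alpha,L)$, where $2^n\approx L$. Assign $0$ to all other vertices of these large simplices' lattice, and extend harmonically in each simplex. The resulting function has energy at most $Cr^n$. So Assumption \ref{a:space} holds with $D=\log_2m$ and $\zeta=\log_2(1/r)$.

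On the ladder we have $D=1$. Interpolating linearly along the ladder at the junction points, and harmonically inside the cells, gives $\zeta=1$.
\end{proof}

\subsection{Infinite Sierpinski carpets}

Let $K\subset[0,1]^k$ be a generalized Sierpinski carpet, made of $m$ copies of itself scaled by $1/l$. We use the following facts about its canonical Dirichlet form \cite{BB,BBKT}, which are collected in \cite[Section 2]{Ka}. The form is regular, strongly local and invariant under the symmetries of the cube. A continuous function lies in its domain exactly when all the $u\circ F_i$ do, and then the self-similar identity holds with $r=l^{d_f-d_w}$. Here $d_f=\log_lm$ and $d_w>2$. The form satisfies two-sided sub-Gaussian heat kernel bounds, so it has a spectral gap. Finally, any two points $x,y\in K$ are joined in $K$ by a path of length at most $C|x-y|$.

\begin{proposition}
Theorem \ref{t:main} holds on the infinite carpet $K_\infty=\bigcup_nl^nK$ whenever $d_s<2$. In particular, it holds on every planar generalized Sierpinski carpet.
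\end{proposition}

\begin{proof}
The condition $d_s<2$ means $r<1$. In the plane it holds because $d_f<2<d_w$. By the spectral gap and self-similarity, the means of a continuous $u\in\cF_K$ over nested subcells of levels $n$ and $n+1$ differ by at most $Cr^{n/2}\cE_K(u)^{1/2}$. Summing over $n$ bounds the oscillation of $u$. By regularity, $\cF_K\subset C(K)$, and Assumption \ref{a:cell} follows.

The graph distance between cells is comparable to the Euclidean distance between their centers, so Assumption \ref{a:space}(a) holds with $D=d_f$. For (b), choose $\theta\in\cF_K$ with values in $[0,1]$, equal to $0$ on the face $x_1=0$ and to $1$ on the face $x_1=1$. By averaging, we may assume that $\theta$ is invariant under the reflections $x_j\mapsto1-x_j$ for $j\ge2$.

Take $l^n\approx L$, and a block of boundedly many lattice cubes of side $l^n$ which contains $B(\alpha,L)$. For each coordinate direction, define a function equal to $1$ on the slab spanned by the block, to rescaled and suitably oriented copies of $\theta$ in the two adjacent layers of cubes, and to $0$ beyond. It is continuous by the symmetry of $\theta$. The product of these $k$ functions equals $1$ on the block, is supported in boundedly many cubes, and has energy at most $Cr^n$. Thus (b) holds with $\zeta=\min(1,d_w-d_f)$.
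\end{proof}

Two limits of the method should be noted. It does not give localization when resistance grows more slowly than a power, as on the hexagonal periodic fractafold, although the proof of Theorem \ref{t:ohm} applies there. It also uses the fact that the noise can take large values of both signs on arbitrarily small cells. It therefore does not cover bounded potentials which are constant on the cells.

\end{document}
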